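# Random regular graphs of large fixed degree have simple spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed $d$, a random $d$-regular graph on $n$ vertices has simple spectrum with high probability. All its eigenvalue gaps exceed $n^{-10}$. We also prove a transfer principle from uniformly random vectors to all nontrivial eigenvectors at once. It gives sup-norm delocalization of order $\sqrt{\log n/n}$, and it shows that no such eigenvector has a zero entry or two equal entries.

## 1. Introduction

### Previous results

Tao and Vu [TV] proved Babai's conjecture that $G(n,1/2)$ has simple spectrum with high probability. Quantitative versions for dense random matrices appear in [NTV, CJMS]. Luh and Vu [LV] studied how sparse the graph can be and reached average degree $n^{\delta}$. Lopatto and Luh [LL] reached a power of $\log n$. In $G(n,p)$, isolated vertices make $\log n$ a barrier. Regular graphs have no such obstruction. Christoffersen, Luh, Nguyen and Wang [CLNW] pose the extension to random regular graphs, of fixed or growing degree, as an open problem.

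Let $G_{n,d}$ be a uniformly random simple $d$-regular graph, with $d\ge3$ fixed and $nd$ even. The following are known to hold with high probability.

- Zero is not an eigenvalue (Huang [H], Mészáros [M]).
- All multiplicities are $n^{o(1)}$, and any fixed number of extreme eigenvalues are simple. This follows from the rigidity and edge universality theorems of Huang, McKenzie and Yau [HMY].
- The bulk statistics are those of the GOE ([O], and He, Huang and Wang [HHW]). The gap universality in [HHW] implies that all but $o(n)$ eigenvalues are simple.
- Eigenvectors of length $\sqrt n$ have entries of size at most $(\log n)^{O(1)}$ (Huang and Yau [HY]). The entries of nontrivial eigenvectors are asymptotically Gaussian with variance in $[0,1]$ (Backhausz and Szegedy [BS]). The variance is one in the bulk [HHW] and at the extreme edge [HHY].

None of these results excludes a repeated eigenvalue.

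### New results

**Theorem 1.** There is an absolute constant $d_0$ such that for every fixed $d\ge d_0$, with probability $1-o(1)$, any two of the $n$ adjacency eigenvalues of $G_{n,d}$ differ by more than $n^{-10}$.

Let $H=\mathbf 1^\perp\subset\mathbb R^n$ and $\mathbb S=\{w\in H:|w|^2=n\}$. Let $\sigma$ be the uniform probability measure on $\mathbb S$.

**Theorem 2.** For every $D\ge1$ there is $d_0(D)$ with the following property. Fix $d\ge d_0(D)$. For Borel sets $\mathcal A=\mathcal A_n\subset\mathbb S$, let $\mathcal A^+$ be the $n^{-D}$-neighbourhood of $\mathcal A$ in $\mathbb S$. Then
$$\mathbb P(G_{n,d}\text{ has an eigenvector in }\mathcal A)\le n^8\sigma(\mathcal A^+)+o(1).$$

**Corollary 3.** For every sufficiently large fixed $d$, with probability $1-o(1)$, every eigenvector $w\in\mathbb S$ of $G_{n,d}$ has the following properties.

1. $\|w\|_\infty\le5\sqrt{\log n}$.
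2. Its empirical entry distribution is within $O(\sqrt{\log n/n})$ of $N(0,1)$ in Kolmogorov distance.
3. $|w_u|\ge n^{-12}$ and $|w_u-w_v|\ge n^{-12}$ for all $u\ne v$.

We do not compute $d_0$, and the method does not reach $d=3$. The GOE prediction for the smallest gap is $n^{-3/2}$. We do not address the exact threshold in $G(n,p)$.

### Method

The proofs in [TV, LV] expose the last row of the matrix. In a regular graph that row is determined by the others. We instead bound the moments of orders $2$ and $-1$ of the absolute characteristic polynomial, each up to a fixed power of $n$. A double zero makes the negative moment too large near the real axis.

The negative moment is an expected volume of approximate eigenvectors. It is a real analogue of the counts of null vectors in [H, M], and is related to the Gaussian perturbations of [BS, HHW]. We estimate it only over *tame* vectors, whose entries look Gaussian down to very fine scales. A continuity argument in the imaginary part of the spectral parameter, of the kind used for local laws, shows that no other vectors matter.

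### Conventions

We work in the configuration model, in which the $N=nd$ half-edges are paired uniformly at random. Its adjacency matrix is $A$, and a loop contributes $2$ to the diagonal. Put $P(z)=\det(z-A|_H)$. We use two facts about random graphs.

- The multigraph is simple with probability at least $c_d>0$, and conditionally on this it is $G_{n,d}$ [B].
- For $G_{n,d}$, with probability $1-o(1)$, all zeros of $P$ have modulus at most $2\sqrt{d-1}+o(1)$ [F].

We write $\operatorname{av}_v=\frac1n\sum_v$. Fix $D$, taking $D=1$ for Theorem 1. The constants $C,c>0$ depend only on $D$, while $C_d,c_d$ may also depend on $d$. We always take $d$ sufficiently large and then let $n\to\infty$.

## 2. The second moment

For $z\in\mathbb C$, let $\omega$ solve $z=\omega^{-1}+(d-1)\omega$ with $|\omega|\le(d-1)^{-1/2}$. Put
$$U(z)=-\log|\omega|-\tfrac{d-2}2\log|1-\omega^2|.$$
This is the logarithmic potential of the Kesten–McKay law. It is locally $\frac12$-Hölder, harmonic off $I_d=[-2\sqrt{d-1},2\sqrt{d-1}]$, and equal to $\log|z|+o(1)$ at infinity.

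**Proposition 4.** For all $z\in\mathbb C$, we have $\mathbb E|\det(z-A)|^2\le C_d\,n^{7/2}e^{2nU(z)}$.

*Proof.* The function $\log\mathbb E|\det(z-A)|^2-2nU(z)$ is subharmonic off $I_d$ and tends to $0$ at infinity. So we may assume $z\in I_d$, where $|\omega|^2=1/(d-1)$.

We use anticommuting variables, as in the physics literature on sparse matrices [MF]. Attach to each vertex four such variables $\psi_a,\bar\psi_a$ for $a=1,2$, and put $\nu_a=\bar\psi_a\psi_a$. Then $\det(z-A)^2$ is the coefficient of $\prod_v\nu_1^v\nu_2^v$ in
$$\prod_ve^{z(\nu_1^v+\nu_2^v)}\prod_{\text{edges }uv}\mathcal K(\psi^u,\psi^v),\qquad \mathcal K(\psi,\psi')=\prod_{a=1}^2(1-\nu_a\nu_a'-\bar\psi_a\psi_a'-\bar\psi_a'\psi_a).$$
We have $1-\nu\nu'=e_0(\nu)e_0(\nu')+e_1(\nu)e_1(\nu')$, where
$$e_0(\nu)=\frac{1-\omega\nu}{\sqrt{1-\omega^2}},\qquad e_1(\nu)=\frac{i(\omega-\nu)}{\sqrt{1-\omega^2}}.$$

From a standard Gaussian vector $X\in\mathbb R^8$, form four real standard Gaussians $g_{jl}$, with $j,l\in\{0,1\}$, and two complex standard Gaussians $h_1,h_2$. Take also four pairs of anticommuting Gaussian variables $\zeta_{aj},\zeta^*_{aj}$, with $\langle\zeta_{aj}\zeta_{aj}^*\rangle=1$. Here $\langle\cdot\rangle$ denotes the joint Gaussian and Berezin expectation. Set
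$$\Omega=h_1\bar\psi_1\bar\psi_2-\bar h_1\psi_1\psi_2+h_2\bar\psi_1\psi_2+\bar h_2\psi_1\bar\psi_2,$$
$$f(\psi)=\sum_{j,l}g_{jl}e_j(\nu_1)e_l(\nu_2)+\Omega+\sum_{a,j}(\zeta_{aj}\bar\psi_a+\zeta_{aj}^*\psi_a)e_j(\nu_{3-a}).$$
Expanding shows that $\langle f(\psi)f(\psi')\rangle=\mathcal K(\psi,\psi')$. The elements $f(\psi^v)$ are even, so Wick's formula writes $\langle\prod_vf(\psi^v)^d\rangle$ as a sum over pairings without signs. Therefore
$$\mathbb E\det(z-A)^2=\frac{\langle\mathcal T^n\rangle}{(N-1)!!},\qquad \mathcal T=\text{the coefficient of }\nu_1\nu_2\text{ in }\big(e^{z(\nu_1+\nu_2)/d}f\big)^d.$$
The polynomial $\mathcal T$ is homogeneous of degree $d$ in $(X,\zeta,\zeta^*)$, and even in $(\zeta,\zeta^*)$. Let $\mathcal T_0$ be its value at $\zeta=\zeta^*=0$. We claim that
$$|\mathcal T_0|\le e^{2U(z)}|X|^d.\tag{1}$$

We have $e^{z\nu/d}e_j(\nu)=\alpha W_{0j}+\alpha'W_{1j}\nu$, where
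$$W=\frac1{\sqrt d}\begin{pmatrix}\sqrt{d-1}&i\omega\sqrt{d-1}\\1&-i(d-1)\omega\end{pmatrix},\qquad|\alpha|^2=\frac d{(d-1)|1-\omega^2|},\qquad|\alpha\alpha'|=1.$$
The matrix $W$ is unitary. Put $G=WgW^T$. Since $\nu_a\Omega=0$ and $\Omega^2=2(|h_1|^2+|h_2|^2)\nu_1\nu_2$,
$$|\mathcal T_0|\le d\,|\alpha^2G_{00}|^{d-2}\Big(|G_{00}G_{11}|+(d-1)\big(|G_{01}G_{10}|+|h_1|^2+|h_2|^2\big)\Big).$$
Normalize $|X|=1$, and put $a=|G_{00}|$, $b=|G_{11}|$ and $y=da/(d-1)$. The large bracket is at most
$$ab+\tfrac{d-1}2(1-a^2-b^2)\le\tfrac{d-1}2\big(1-\tfrac{d-2}dy^2\big).$$
Hence $|\mathcal T_0|\le e^{2U}\big(\frac d2y^{d-2}-\frac{d-2}2y^d\big)\le e^{2U}$, which proves (1).

Finally, $(\mathcal T-\mathcal T_0)^5=0$, so $\mathcal T^n=\sum_{j\le4}\binom nj\mathcal T_0^{n-j}(\mathcal T-\mathcal T_0)^j$. By (1) and homogeneity,
$$|\langle\mathcal T^n\rangle|\le C_de^{2nU}\sum_{l=0}^4n^l\,\mathbb E|X|^{N-2l}.$$
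Now use $\mathbb E|X|^{N-2l}\le(N+6-2l)!!\le CN^{7/2-l}(N-1)!!$. ∎

The same bound holds for $\mathbb E|P(z)|^2$ when $|\operatorname{Re}z|\le4\sqrt d$, since then $|z-d|\ge1$.

## 3. Tame vectors

For a large constant $T=T(D)$, put
$$\eta_*=n^{-D-12},\qquad L=n^{D+15},\qquad k=\lceil15(D+15)\rceil,\qquad\tau=\sqrt{T\log n/n}.$$
For $w\in\mathbb R^n$, let $\Lambda_w(\zeta)=\operatorname{av}_ve^{\zeta w_v}$ and
$$\mathcal N(w)=\max\Big\{\frac{\|w\|_\infty}{\sqrt{T\log n}},\ \frac1\tau\sup_{|\operatorname{Im}\zeta|\le L^4}e^{-T(\operatorname{Re}\zeta)^2}\big|\Lambda_w(\zeta)-e^{\zeta^2/2}\big|\Big\}.$$
We call $w$ **tame** if $w\in\mathbb S$ and $\mathcal N(w)\le1$.

**Lemma 5.** The function $\min(\mathcal N,1)$ is $L^5$-Lipschitz. If $T$ is large enough, then $\sigma(\mathcal N\ge1/4)\le L^{-40}$.

*Proof.* On the cube $\|w\|_\infty\le2\sqrt{T\log n}$, the partial derivatives in $w$ of $e^{-T(\operatorname{Re}\zeta)^2}\Lambda_w(\zeta)$ are at most $2L^4$. This gives the first claim.

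Let $X$ be standard Gaussian in $\mathbb R^n$. The variables
$$e^{\zeta X_v-T(\operatorname{Re}\zeta)^2}\,\mathbf 1\{X_v^2\le T\log n\}$$
are bounded by $n^{1/4}$ and have second absolute moment at most $1$. The truncation changes their means by at most $2n^{-T/4}$. Apply Bernstein's inequality on an $n^{-2}$-net of the rectangle $|\operatorname{Re}\zeta|\le\log n$, $|\operatorname{Im}\zeta|\le L^4$. When $\|X\|_\infty\le\sqrt{T\log n}$, the function in the supremum is $n$-Lipschitz on this rectangle and negligible for larger $|\operatorname{Re}\zeta|$. Together with the Gaussian tail bound for $\|X\|_\infty$, this gives
$$\mathbb P(\mathcal N(X)\ge1/8)\le L^5n^{-c_0T},$$
with $c_0>0$ absolute.

Write $X=\bar X\mathbf 1+rw$, where $w$ has law $\sigma$ and is independent of $(\bar X,r)$. The event $|\bar X|+|r-1|\le L^{-6}$ has probability at least $L^{-12}$. On it, $\mathcal N(w)\ge1/4$ implies $\mathcal N(X)\ge1/8$. So $\sigma(\mathcal N\ge1/4)\le L^{17}n^{-c_0T}$. ∎

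We now fix such a $T$.

**Lemma 6.** Let $w$ be tame.

(a) We have $\operatorname{av}_ve^{w_v^2/(8T)}\le3$. If $|S|=pn$, then $\sum_{v\in S}w_v^2\le8T|S|\log(3/p)$.

(b) If $\operatorname{av}_u|c_u|^2\le1$, then $\int_{-L^3}^{L^3}|\operatorname{av}_uc_ue^{itw_u}|^k\,dt\le C$. The same holds for larger exponents.

(c) The function $h(\zeta)=e^{-\zeta^2/2}\Lambda_w(\zeta)-1$ satisfies $|h(\zeta)|\le C\tau\min(1,|\zeta|^3)e^{T|\zeta|^2}$ on $\mathbb C$.

*Proof.* (a) For real $x$ we have $\Lambda_w(x)\le2e^{Tx^2}$. Average this over $x\sim N(0,1/(4T))$. The second claim follows by Jensen's inequality.

(b) This is the Halász–Montgomery large values argument. Let $\Omega\subset[-L^3,L^3]$ be the set where the exponential sum has modulus at least $y$. Integrate the sum over $\Omega$ against its conjugate phase, and apply Cauchy–Schwarz in $u$. This gives
$$y^2|\Omega|^2\le\iint_{\Omega^2}|\Lambda_w(it-it')|\,dt\,dt'\le\sqrt{2\pi}\,|\Omega|+\tau|\Omega|^2.$$
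So $|\Omega|\le6y^{-2}$ when $y^2\ge2\tau$. The sum is bounded by $1$, so the integral is at most $C+2L^3(2\tau)^{k/2}\le C$.

(c) The bound $|h(\zeta)|\le\tau e^{T|\zeta|^2}$ follows from tameness if $|\operatorname{Im}\zeta|\le L^4$. Otherwise it follows from $|\Lambda_w(\zeta)|\le\Lambda_w(\operatorname{Re}\zeta)$. Since $w\in\mathbb S$, the function $h$ vanishes to order three at $0$. Apply the Schwarz lemma. ∎

## 4. A small-ball estimate and the proofs of the theorems

Fix $|E|\le3\sqrt d$. For $0<\beta<1/(d-1)$, put
$$\rho=\frac{2\beta E}{(1+\beta)(1+(d-1)\beta)},\qquad V=(1+\beta)(1-\rho^2),\qquad\delta^2=V\Big(\frac1\beta-(d-1)\Big).$$
The quantity $|\rho|$ is nondecreasing in $\beta$ and at most $|E|/d$. So $\delta$ decreases strictly from $\infty$ to $0$, and we may use $\delta$ as the parameter. Put also
$$s^2=\frac\beta{(1+\beta)V},\qquad\theta=\frac{\rho(1-\beta)}{2V},\qquad\gamma=\frac{\rho^2-\beta}V,$$
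$$b_0=((1+\beta)V)^{-1/4},\qquad\ell=1+\delta^2\theta^2-2\theta E+d\gamma.$$
Uniformly in $E$ and $\delta$,
$$s^{-2}=dV+\delta^2,\qquad|\rho|,|\theta|\le Cd^{-1/2},\qquad|\gamma|,|V-1|,|b_0-1|\le C/d.\tag{2}$$

The following is the main estimate. It is proved in Section 5.

**Proposition 7.** If $w$ is tame, $|E|\le3\sqrt d$ and $\delta\ge\eta_*/2$, then
$$\mathbb E\exp\Big(-\frac{|(A-E)w|^2}{2\delta^2}\Big)\le n\,(\delta s)^{n-1}b_0^{-N}e^{n(\ell-1)/2}.$$

Its exponential rate matches that of Proposition 4, in the following sense.

**Lemma 8.** For all $\eta,\delta>0$,
$$\Phi:=\log s-d\log b_0+\tfrac12(\ell-\eta^2/\delta^2)\le-U(E+i\eta).$$

*Proof.* Let $y=\beta^{-1/2}+(d-1)\beta^{1/2}$, which increases with $\delta$. Substitution gives $E=d\rho+\delta^2\theta$, and then
$$\ell\delta^2=(y^2-4(d-1))(1-E^2/y^2).\tag{3}$$
Suppose first that $y>|E|$. Choose $\varphi\in(0,\pi)$ with $\cos\varphi=E/y$. Then $\omega=\sqrt\beta e^{-i\varphi}$ is the root attached to $E+i\eta'$, where $\eta'=\delta\sqrt\ell$. Also $|1-\omega^2|^2=(1+\beta)V$. Hence
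$$\log s-d\log b_0=-U(E+i\eta'),\qquad\partial_{\eta'}U(E+i\eta')=-\operatorname{Im}\frac\omega{1-\omega^2}=\frac{\eta'}{\delta^2}.$$
So $\Phi=-U(E+i\eta')+(\eta'^2-\eta^2)/(2\delta^2)$, and
$$\partial_\beta\Phi=(\eta^2-\ell\delta^2)\,\delta^{-3}\,\partial_\beta\delta.$$
Both sides are real analytic in $\beta$, so this identity holds on all of $(0,1/(d-1))$. By (3), as $\delta$ increases, $\eta^2-\ell\delta^2$ changes sign exactly once, from positive to negative. Thus $\Phi$ is largest when $\eta'=\eta$. ∎

Let $g$ be a standard Gaussian vector in $H$, independent of $A$. Let $\mathcal E$ be the event $\sqrt n/2\le|g|\le2\sqrt n$. For $z=E+i\eta$, define
$$x(z)=((A-E)^2+\eta^2)^{-1/2}g,\qquad w(z)=\sqrt n\,x(z)/|x(z)|\in\mathbb S.$$

**Lemma 9.** Let $|E|\le3\sqrt d$ and $\eta\ge\eta_*$. If $\mathcal B$ is a Borel set of tame vectors, then
$$\mathbb E\Big[\frac{e^{nU(z)}}{|P(z)|}\,\mathbf 1_{\mathcal E}\,\mathbf 1\{w(z)\in\mathcal B\}\Big]\le n^2(1+\eta)\,\sigma(\mathcal B).$$

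*Proof.* Given $A$, the vector $x(z)$ has density
$$(2\pi)^{-(n-1)/2}|P(z)|\exp\big(-\tfrac12|(A-E)x|^2-\tfrac12\eta^2|x|^2\big).$$
Write $x=w/\delta$ with $w\in\mathbb S$. By Stirling's formula,
$$(2\pi)^{-(n-1)/2}dx\le C\sqrt n\,e^{n/2}\delta^{-n}\,d\delta\,d\sigma(w).$$
On $\mathcal E$ we have $\eta/2\le\delta\le4d+2\eta$. By Proposition 7, the expectation is at most
$$Cn^{3/2}\sigma(\mathcal B)\int_{\eta/2}^{4d+2\eta}e^{n(\Phi+U(z))}\frac{d\delta}{s\delta}.$$
By Lemma 8 and (2), the integral is at most $C_d(1+\eta)\log n$. ∎

Let $\mathcal R=\{E+i\eta:|E|\le3\sqrt d,\ \eta_*\le\eta\le L^3\}$. Call $A$ **good** if, with probability at least $3/4$ over $g$, the event $\mathcal E$ holds and $w(z)$ is tame for all $z\in\mathcal R$.

**Lemma 10.** The matrix $A$ is good with probability $1-O(1/L)$.

*Proof.* Take a grid in $\mathcal R$, including its top edge, with mesh at most $L^{-7}$ and at most $L^{18}$ points. At a grid point, Proposition 4 gives $|P(z)|\le L^{10}e^{nU(z)}$ with probability at least $1-L^{-19}$. Lemmas 9 and 5 then give
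$$\mathbb P\big(\mathcal E,\ \tfrac12\le\mathcal N(w(z))\le1\big)\le L^{-19}+2n^2L^{13}L^{-40}.$$
So the following hold with probability $1-O(1/L)$ over $(A,g)$: the event $\mathcal E$ occurs, no grid point has $\mathcal N(w(z))\in[\frac12,1]$, and $\mathcal N(\sqrt n\,g/|g|)<\frac14$.

On the top edge, $w(z)$ is within $C_d\sqrt nL^{-6}$ of $\sqrt n\,g/|g|$, so $\mathcal N(w(z))<\frac12$ there. The map $z\mapsto w(z)$ has Lipschitz constant at most $\sqrt n/\eta_*\le L$. Hence $\min(\mathcal N(w(z)),1)$ changes by $o(1)$ between neighbouring grid points, and it cannot jump over $[\frac12,1)$. It follows that $\mathcal N(w(z))<\frac12$ on the grid and $\mathcal N(w(z))<1$ on $\mathcal R$. Markov's inequality finishes the proof. ∎

### Proofs of Theorems 1 and 2

Let $J$ be the integral of $|P|^2e^{-2nU}$ over the rectangle $|\operatorname{Re}z|\le4\sqrt d$, $|\operatorname{Im}z|\le3n^{-2}$. By Proposition 4, $\mathbb EJ\le C_dn^{3/2}$. Let $\mathcal G$ be the event that $A$ is good, $J\le n^2$, and all zeros of $P$ lie in $[-\frac52\sqrt d,\frac52\sqrt d]$. For $G_{n,d}$ this event has probability $1-o(1)$.

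Assume $\mathcal G$, and let $\lambda$ be a zero of $P$. The submean inequality on discs of radius $n^{-2}$ and the Hölder continuity of $U$ give
$$|P(z)|\le C_dn^3e^{nU(\lambda)}\qquad\text{for }|z-\lambda|\le n^{-2}.$$
Let $\eta\le n^{-10}$ and $j\in\{1,2\}$. Suppose that at least $j$ zeros, counted with multiplicity, lie within $\eta$ of $\lambda$. Dividing $P$ by their linear factors and applying the maximum principle gives
$$|P(E+i\eta)|\le C_dn^3(n^2\eta)^je^{nU(E+i\eta)}\qquad\text{for }|E-\lambda|\le\eta.\tag{4}$$

For $\mathcal B\subset\mathbb S$ and $z=E+i\eta$, define
$$Z(\eta,\mathcal B)=\int_{-3\sqrt d}^{3\sqrt d}\frac{e^{nU(z)}}{|P(z)|}\,\mathbb P_g\big(\mathcal E,\ w(z)\text{ is tame},\ w(z)\in\mathcal B\big)\,dE.$$
Lemma 9 gives $\mathbb EZ(\eta,\mathcal B)\le C_dn^2\sigma(\mathcal B)$ for $\eta_*\le\eta\le1$. This remains true, with a larger $C_d$, for $G_{n,d}$.

*Theorem 1.* On $\mathcal G$, the eigenvalue $d$ is far from the others. Suppose that two zeros of $P$ are within $\eta=n^{-10}$ of each other. Then (4) with $j=2$ gives
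$$Z(\eta,\mathbb S)\ge c_dn^{-7}\eta^{-1}=c_dn^3.$$
By Markov's inequality this has probability $O(1/n)$. ∎

*Theorem 2.* Assume that $\mathcal G$ holds and all gaps exceed $n^{-10}$. Let $\sqrt n\,\phi\in\mathcal A$ be an eigenvector with eigenvalue $\lambda$. For $z=E+i\eta_*$ with $|E-\lambda|\le\eta_*$, on $\mathcal E$ we have
$$|\lambda-z|\,x(z)=\langle g,\phi\rangle\phi+O(\eta_*n^{21/2}).$$
If also $\langle g,\phi\rangle\ge1/10$, then $|w(z)-\sqrt n\phi|\le C\eta_*n^{11}<n^{-D}$. This last condition on $g$ has probability more than $0.45$, and $A$ is good. So the probability in the definition of $Z(\eta_*,\mathcal A^+)$ is at least $1/5$ for these $E$. By (4) with $j=1$, we get $Z(\eta_*,\mathcal A^+)\ge c_dn^{-5}$. This has probability at most $C_dn^7\sigma(\mathcal A^+)$. ∎

*Corollary 3.* Apply Theorem 2 with $D=12$. For (1), use the spherical cap bound $\sigma(|w_v|\ge t)\le2e^{-t^2/2}$. For (2), write a uniform vector as $(X-\bar X\mathbf 1)/r$, as in Lemma 5, and use the Dvoretzky–Kiefer–Wolfowitz inequality and concentration of $\bar X$ and $r$. For (3), note that $w_u$ and $w_u-w_v$ have bounded densities under $\sigma$. In each case the set $\mathcal A$ of violating vectors has $\sigma(\mathcal A^+)=O(n^{-10})$. ∎

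## 5. Proof of Proposition 7

Fix a tame $w$, and fix $E$ and $\delta$. Choose constants
$$1\gg\varepsilon\gg\varepsilon_0\gg\vartheta\gg1/d,$$
each sufficiently small in terms of $D$ and the preceding ones. Put $\kappa=\varepsilon^3$. The constants $C,c$ do not depend on these choices.

### 5.1 Fourier inversion

For points $x=(w,\xi)$ and $x'=(w',\xi')$ of $\mathbb R^2$, define
$$K(x,x')=e^{2\theta ww'+i(\xi w'+\xi'w)},\qquad b(x)=b_0\,e^{V\xi^2/2-i\rho w\xi-\gamma w^2/2}.$$
In such kernels, $w$ and $\xi$ denote scalars. For a vector $\xi\in\mathbb R^n$, put $x_v=(w_v,\xi_v)$ and
$$\chi(\xi)=\mathbb E\,e^{\theta w^TAw+i\xi^TAw}=\mathbb E\prod_{\text{edges }uv}K(x_u,x_v).$$
Since $Aw\in H$, the function $\chi$ is invariant under adding multiples of $\mathbf 1$ to $\xi$.

For $y\in H$, completing the square gives
$$e^{-|y|^2/(2\delta^2)}=e^{\theta w^Ty+\delta^2\theta^2n/2}\Big(\frac{\delta^2}{2\pi}\Big)^{\frac{n-1}2}\int_He^{i\xi^T(y+\delta^2\theta w)-\delta^2|\xi|^2/2}\,d\xi.$$
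Take $y=(A-E)w$ and average over $A$. It then suffices to prove
$$\int_He^{-\delta^2|\xi|^2/2}|\chi(\xi)|\,d\xi\le n\mathcal M,\qquad\mathcal M=(2\pi s^2)^{\frac{n-1}2}b_0^{-N}e^{N\gamma/2}.\tag{5}$$

The next lemma reduces this to a question about singular values. Similar bounds for permanents are used in [HN].

**Lemma 11.** Let $a_v\ne0$ be complex numbers. Let $t_1\ge\dots\ge t_n$ be the singular values of $M=\big(\frac1na_ua_vK(x_u,x_v)\big)_{u,v}$. For every $t>t_1$,
$$|\chi(\xi)|\le t^{N/2}\prod_v|a_v|^{-d}\prod_j(1-t_j/t)^{-1/2}.$$

*Proof.* By Takagi's factorization, $M=W\operatorname{diag}(t_j)W^T$ with $W$ unitary. Let $f=W\operatorname{diag}(\sqrt{t_j})X$, with $X$ standard Gaussian in $\mathbb R^n$. Then $\mathbb Ef_uf_v=M_{uv}$, and Wick's formula gives
$$\chi(\xi)\prod_va_v^d=\frac{n^{N/2}\,\mathbb E\prod_vf_v^d}{(N-1)!!}.$$
By the AM–GM inequality,
$$n^{N/2}\prod_v|f_v|^d\le|f|^N\le(Nt/e)^{N/2}e^{|f|^2/(2t)}.$$
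Now use $|f|^2=\sum t_jX_j^2$ and $(N-1)!!\ge(N/e)^{N/2}$. ∎

### 5.2 Oscillation of the kernel

Given $\xi\in\mathbb R^n$, put
$$\hat\mu(a,t)=\operatorname{av}_ue^{i(a\xi_u+tw_u)},\qquad q_v=\operatorname{av}_{v'}|\hat\mu(x_v-x_{v'})|^2\in[1/n,1].$$
The numbers $q_v$ are also invariant under adding multiples of $\mathbf 1$ to $\xi$.

**Lemma 12.** Let $\kappa'\ge|\theta|$ and $\alpha,\alpha'\in\mathbb C^n$. The matrix with entries $\frac1n\alpha_u\alpha'_ve^{-\kappa'(w_u^2+w_v^2)}K(x_u,x_v)$ has operator norm at most
$$(\operatorname{av}_v|\alpha_v|^8q_v)^{1/8}\,(\operatorname{av}_v|\alpha'_v|^8q_v)^{1/8}.$$

*Proof.* Expanding $e^{2\theta w_uw_v}$ in a power series writes $e^{2\theta w_uw_v-\kappa'(w_u^2+w_v^2)}$ as $\langle y_u,y'_v\rangle$, with vectors of norm at most $1$. Entrywise multiplication by such a matrix does not increase the operator norm. So it suffices to bound $\|\mathsf D X\mathsf D'\|$, where
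$$X_{uv}=\tfrac1ne^{i(\xi_uw_v+\xi_vw_u)},\qquad\mathsf D=\operatorname{diag}|\alpha_v|,\qquad\mathsf D'=\operatorname{diag}|\alpha'_v|.$$
The square of this norm is the spectral radius of $\mathsf D'^2X^*\mathsf D^2X$. As $X$ is symmetric, this is at most $\|\mathsf D'^2X\|\,\|\mathsf D^2X\|$. Finally,
$$\|\mathsf D^2X\|^4\le\|\mathsf D^2XX^*\mathsf D^2\|_{\rm HS}^2=\operatorname{av}_{v,v'}|\alpha_v\alpha_{v'}|^4|\hat\mu(x_v-x_{v'})|^2\le\operatorname{av}_v|\alpha_v|^8q_v.\qquad∎$$

**Lemma 13.** Let $|S|=m=pn\ge1$, and fix the coordinates of $\xi$ outside $S$. Let $\varphi_v\ge0$ be functions with $\int_{-3L}^{3L}\varphi_v\le C$. Then
$$\int_{[-3L,3L]^S}\prod_{v\in S}\big(q_v^k+\varphi_v(\xi_v)\big)\,d\xi_S\le(C/p)^{Cm}.$$

*Proof.* If $m\le n^{2/3}$, the trivial bound $(6L+C)^m$ suffices. Assume $m>n^{2/3}$. For fixed $\xi$ and a free variable $t$, put
$$q_v(t)=\operatorname{av}_{v'}|\hat\mu((w_v,t)-x_{v'})|^2=\operatorname{av}_{v',u,u'}\cos\big[(w_v-w_{v'})(\xi_u-\xi_{u'})+(t-\xi_{v'})(w_u-w_{u'})\big].$$
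Then $q_v=q_v(\xi_v)$. Jensen's inequality and Lemma 6(b) give $\int_{-3L}^{3L}q_v(t)^k\,dt\le C$.

Each cosine is $2\sqrt n$-Lipschitz in $t$. By Hoeffding's inequality and a net, there is a list $\mathcal J$ of $\lceil\sqrt n\rceil$ triples $(v',u,u')$ whose sample average $q_{\mathcal J,v}(t)$ is within $n^{-1/5}$ of $q_v(t)$, for all $v$ and all $|t|\le3L$. Put $\psi_v=|q_{\mathcal J,v}|+n^{-1/5}$. Then $q_v\le\psi_v(\xi_v)$, and
$$\int_{-3L}^{3L}\psi_v^k\le C\quad\text{for all }v.\tag{6}$$

The functions $\psi_v$ depend only on $\mathcal J$ and on the $O(\sqrt n)$ coordinates of $\xi$ indexed in it. Fix these data, subject to (6), and integrate over the other coordinates. This gives at most $C^m$ times the factors $1+\varphi_v(\xi_v)$ of the fixed coordinates in $S$. Integrating over those coordinates and summing over $\mathcal J$ costs $e^{O(\sqrt n\log n)}\le2^m$. ∎

**Lemma 14.** If $\|\xi\|_\infty\le L$ and $\operatorname{av}_vq_v\ge1-\vartheta^4$, then $\operatorname{av}_{u,v}\min(|\xi_u-\xi_v|,1)^2\le C\vartheta^2$.

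*Proof.* We combine Bogolyubov's argument with Hyers' stability argument for additive maps. Write $[t]=\min(|t|,1)$. For $y\in\mathbb R^2$, put $\|y\|_*=(1-|\hat\mu(y)|^2)^{1/2}$, so that
$$\|(a,t)\|_*^2=\tfrac12\operatorname{av}_{u,v}\big|1-e^{i(a(\xi_u-\xi_v)+t(w_u-w_v))}\big|^2.$$
Thus $\|\cdot\|_*$ is even and subadditive. It satisfies $\|(a,0)\|_*\le L|a|$ and $\|(0,t)\|_*\le|t|$. By tameness,
$$[t]\le2\|(0,t)\|_*+o(1)\qquad\text{for }|t|\le L^4.\tag{7}$$

By hypothesis there is a vertex $v_0$ such that $I=\{v:\|x_v-x_{v_0}\|_*\le\vartheta\}$ has at least $(1-\vartheta^2)n$ elements. The function $F(t)=\frac1n\sum_{v\in I}e^{itw_v}$ is within $\vartheta^2+\tau$ of $e^{-t^2/2}$ for $|t|\le L^3$. For $0\le a\le1$, Lemma 6(b) therefore gives
$$\int(1-|t|/L^3)_+|F(t)|^{2k}e^{-ita}\,dt=\sqrt{\pi/k}\,e^{-a^2/(4k)}+O(\vartheta^2)\ge c.$$
The Fourier transform of $(1-|t|/L^3)_+$ at $y$ is at most $4/(L^3y^2)$. So some sum
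$$w_{v_1}+\dots+w_{v_k}-w_{v_{k+1}}-\dots-w_{v_{2k}},\qquad v_j\in I,$$
lies within $1/(nL)$ of $a$. Let $\psi(a)$ be the corresponding signed sum of the $\xi_{v_j}$. Then $|\psi(a)|\le2kL$ and $\|(a,\psi(a))\|_*\le C\vartheta$.

Put $\alpha=\psi(1)$ and $\varphi(a)=\psi(a)-\alpha a$. For $a\in[0,1]$, write $2a=a'+j$ with $a'\in[0,1]$ and $j\in\{0,1\}$. Subadditivity and (7) give $|2\varphi(a)-\varphi(a')|\le C\vartheta$. Taking suprema yields $\sup|\varphi|\le C\vartheta$. By subadditivity again,
$$\|a(1,\alpha)\|_*\le C\vartheta(1+|a|)\qquad\text{for all real }a.\tag{8}$$

For $u,v\in I$, subtract $(w_u-w_v)(1,\alpha)$ from $x_u-x_v$, and apply (7) and (8). Averaging gives
$$\operatorname{av}_{u,v}[\xi_u-\xi_v-\alpha(w_u-w_v)]^2\le C\vartheta^2.$$
Next integrate the square of (8) over $a\in[0,1]$, using $\int_0^1(1-\cos ay)\,da\ge c[y]^2$. This gives
$$\operatorname{av}_{u,v}[\xi_u-\xi_v+\alpha(w_u-w_v)]^2\le C\vartheta^2.$$
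The two bounds together prove the lemma. ∎

### 5.3 Gaussian frequencies

In this subsection $\xi\sim N(0,s^2I_n)$. Recall that $s^2\le2/d$. The convex set
$$\mathcal C=\Big\{\xi:\ \Big|\sum_v\xi_v\Big|\le10s\sqrt n,\quad\operatorname{av}_ve^{\xi_v^2/\varepsilon^2}\le10\Big\}$$
has probability at least $3/4$. On $\mathcal C$, Lemma 6(a) gives
$$\operatorname{av}_u\big(|b(x_u)|e^{\kappa w_u^2}\big)^8\le C.\tag{9}$$
If a Hilbert-space-valued function $F(\xi)$ is $a$-Lipschitz on $\mathcal C$, then Gaussian isoperimetry gives
$$\mathbb P\big(\mathcal C,\ \|F\|>2(\mathbb E\|F\|^2)^{1/2}+y\big)\le e^{-y^2/(2a^2s^2)}.\tag{10}$$

Put $\tilde K(x,x')=b(x)b(x')K(x,x')$ and $\mathbf e=\mathbf 1/\sqrt n$. Define
$$R(\xi)=\tfrac1n\big(\tilde K(x_u,x_v)-1\big)_{u,v},\qquad Q(\xi)=\big(\operatorname{Re}\mathbf e^TR\mathbf e+20|R\mathbf e|^2\big)_+,$$
$$\Delta(\xi)=\max_v\sup_{|t|\le3L}e^{-\kappa w_v^2}\Big|\operatorname{av}_uK((w_v,t),x_u)\,b(x_u)-\frac1{b(w_v,t)}\Big|.$$

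**Lemma 15.**

(a) On $\mathcal C$, the trace norm of $R$ is at most $C\varepsilon$.

(b) $\mathbb E[\mathbf 1_{\mathcal C}e^{NQ}]\le n^{1/2}$.

(c) On $\mathcal C$ we have $\Delta\le C$. For $y\ge n^{-1/4}$, we have $\mathbb P(\mathcal C,\Delta\ge y)\le e^{-c\kappa Ny^2}$.

*Proof.* **(a)** Define $\phi(x)\in\ell^2$ by
$$\phi_{jl}(w,\xi)=\frac{(\xi/(2\varepsilon))^j\,(w/(4\sqrt T))^l}{\sqrt{j!\,l!}},\qquad j,l\ge0.$$
Then $\|\phi\|^2=e^{\xi^2/(4\varepsilon^2)+w^2/(16T)}$ and $\|\partial_\xi\phi\|^2\le\varepsilon^{-2}e^{\xi^2/(2\varepsilon^2)+w^2/(16T)}$. By Lemma 6(a), the following bounds hold on $\mathcal C$ and also in expectation:
$$\operatorname{av}_v\|\phi(x_v)\|^2\le C,\qquad\operatorname{av}_v\|\partial_\xi\phi(x_v)\|^2\le C\varepsilon^{-2}.\tag{11}$$

For a kernel $G(x,x')=\sum c_{\iota\iota'}\phi_\iota(x)\phi_{\iota'}(x')$, put $\|G\|_1=\sum|c_{\iota\iota'}|$. Let $\mathbf z\in\mathbb C^4$ consist of the four rescaled variables. If $G$ is entire and $|G|\le e^{|\mathbf z|^2/4}$, then Cauchy's estimates give $\|G\|_1\le C$. By (2),
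$$\log\tilde K=i(\xi w'+\xi'w)+\tfrac12(\xi^2+\xi'^2)+O\big(d^{-1/2}(1+|\mathbf z|^2)\big).$$
The first two terms are $O(\varepsilon|\mathbf z|^2)$ and $O(\varepsilon^2|\mathbf z|^2)$. Taylor's formula therefore gives
$$\tilde K=1+G_1+G_2+G_3,\qquad\|G_j\|_1\le C\varepsilon^j,\tag{12}$$
where
$$G_1=i(\xi w'+\xi'w),\qquad G_2=\tfrac12(\xi^2+\xi'^2)-\tfrac12(\xi w'+\xi'w)^2.$$
Part (a) follows from (11) and (12).

**(b)** Let $\nu=\operatorname{av}_v\delta_{x_v}$ be the empirical measure, and let $\bar\nu=\mathbb E\nu$. Define
$$f(x)=\int(\tilde K(x,x')-1)\,d\bar\nu(x'),\qquad Y=\int\phi\,d(\nu-\bar\nu).$$
The measure $\nu-\bar\nu$ annihilates functions of $w$ alone. Writing $\bar\xi=\operatorname{av}_v\xi_v$, we obtain from (12)
$$\mathbf e^TR\mathbf e=2\nu(f)-\bar\nu(f)-(\operatorname{av}_v\xi_vw_v)^2+O(\varepsilon^3\|Y\|^2),$$
$$(R\mathbf 1)_v=f(x_v)+iw_v\bar\xi+O(\varepsilon^2\|\phi(x_v)\|\,\|Y\|).$$
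On $\mathcal C$ we have $N\bar\xi^2\le200$. Hence, on $\mathcal C$,
$$NQ\le\big(N\nu(2\operatorname{Re}f+C|f|^2)\big)_++N|\bar\nu(f)|+C\varepsilon^3N\|Y\|^2+C.\tag{13}$$

By (11), $Y$ is $C/(\varepsilon\sqrt n)$-Lipschitz on $\mathcal C$. The Gaussian Poincaré inequality gives $\mathbb E\|Y\|^2\le C/(\varepsilon^2N)$. So (10) yields
$$\mathbb E\big[\mathbf 1_{\mathcal C}e^{c\varepsilon^2N\|Y\|^2}\big]\le C.\tag{14}$$

We next estimate $f$. For $\xi'\sim N(0,s^2)$, a Gaussian integration gives
$$\mathbb E_{\xi'}K(x,x')b(x')=b_0\sqrt{1+\beta}\,\exp\Big(-\frac{\beta w^2}{2V}+\Big(\frac{\rho w}V+i\xi\Big)w'+\frac{V-1}{2V}w'^2\Big).\tag{15}$$
Multiplying by $b(x)$, we get
$$\mathbb E_{\xi'}\tilde K(x,x')=V^{-1/2}\exp\Big(\frac{w'^2}2-\frac{(w'-\rho w-iV\xi)^2}{2V}\Big)=\mathbb E_Xe^{\zeta w'-\zeta^2/2}.\tag{16}$$
Here $\zeta=\rho w+iV\xi+\sqrt{V-1}\,X$ with $X\sim N(0,1)$, and the square root may be imaginary. Thus $f(x)=\mathbb E_Xh(\zeta)$, with $h$ as in Lemma 6(c). With $r=|\xi|+(1+|w|)/\sqrt d$, it follows that
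$$|f(x)|\le C\tau r^3e^{Cr^2},\qquad\bar\nu(|f|^2)\le C\tau^2d^{-3}.\tag{17}$$

Write $h(\zeta)=\sum_{j\ge3}h_j\zeta^j$. Then $j!\,h_j=\operatorname{av}_v\mathrm{He}_j(w_v)$, where $\mathrm{He}_j$ is the Hermite polynomial. Cauchy's estimates give $j!\,h_j^2\le C^j\tau^2$. Since $V-1-V^2s^2=-\rho^2$, we have $\mathbb E_{\xi,X}\zeta^j=\rho^j\mathrm{He}_j(w)$. Hence
$$|\bar\nu(f)|=\Big|\sum_{j\ge3}\rho^jj!\,h_j^2\Big|\le C\tau^2d^{-3/2}.\tag{18}$$

Finally, put
$$\Xi_v=d\,(2\operatorname{Re}f+C|f|^2)(x_v)\,\mathbf 1\{\xi_v^2\le\varepsilon^2\log(10n)\}.$$
On $\mathcal C$, the first term in (13) is $(\sum\Xi_v)_+$. The $\Xi_v$ are independent, and (17) gives $|\Xi_v|\le n^{-1/3}$. Since $\varepsilon^2d$ is large, the truncation changes $\sum\mathbb E\Xi_v$ by $o(1)$. By (17) and (18),
$$\log\mathbb Ee^{2\sum\Xi_v}\le2\sum\mathbb E\Xi_v+4\sum\mathbb E\Xi_v^2\le Cd^{-1/2}\log n.$$
Combine this with (13), (14), (18) and Cauchy–Schwarz. We obtain $\mathbb E[\mathbf 1_{\mathcal C}e^{NQ}]\le Cn^{C/\sqrt d}\le n^{1/2}$.

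**(c)** The bound $\Delta\le C$ follows from (9). Fix $(v,t)$, and let $F(\xi)$ be the weighted difference in the definition of $\Delta$. By (15),
$$\mathbb E\operatorname{av}_uK((w_v,t),x_u)b(x_u)=b_0\sqrt{1+\beta}\,e^{-\beta w_v^2/(2V)}\,\mathbb E_X\Lambda_w\Big(\frac{\rho w_v}V+it+\sqrt{1-V^{-1}}\,X\Big).$$
Replacing $\Lambda_w(\zeta)$ by $e^{\zeta^2/2}$ amounts to taking $w'\sim N(0,1)$ in (15). By (16), this gives exactly $1/b(w_v,t)$. The range $|X|>n$ is negligible, so tameness gives $|\mathbb EF|\le C\tau$. By independence, $\operatorname{Var}F\le C/n$.

Differentiating in $\xi_u$ multiplies the $u$-th summand by $iw_v+V\xi_u-i\rho w_u$. Since $|w_v|e^{-\kappa w_v^2/2}\le\kappa^{-1/2}$, the bound (9) shows that $F$ is $C/\sqrt{\kappa n}$-Lipschitz on $\mathcal C$. It is also $n$-Lipschitz in $t$ there. Apply (10) on a net of at most $L^2$ pairs $(v,t)$. ∎

### 5.4 Proof of (5)

By (2), $\mathcal M\ge C^{-n}(d+\delta^2)^{-n/2}$. We split $H$ into three regions.

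**Region I: $|\xi|>L$.** We have $|\chi|\le e^{N|\theta|}$ and $\delta L\ge n^3/2$. The contribution is at most
$$e^{N|\theta|-\delta^2L^2/4}(4\pi/\delta^2)^{(n-1)/2}=o(\mathcal M).$$

**Region II: $|\xi|\le L$ and $\operatorname{av}_vq_v<1-\vartheta^4$.** Take $a_v=e^{-|\theta|w_v^2}q_v^{-1/8}$. Lemma 12 gives $\|M\|\le1$. Apply Lemma 11 with $t=d/(d-1)$, and then the AM–GM inequality:
$$|\chi|\le(4d)^{n/2}e^{N|\theta|}\prod_vq_v^{d/8}\le e^{-\vartheta^4N/10}\prod_vq_v^k.$$
The inequality $1-\cos y\le y^2/2$ gives $1-\operatorname{av}_vq_v\le8|\xi|^2/n$, so $|\xi|^2\ge\vartheta^4n/8$. Thicken the region by a unit segment in the direction of $\mathbf 1$, and apply Lemma 13 with $S=[n]$. The contribution is at most
$$C^ne^{-c\vartheta^4(d+\delta^2)n}=o(\mathcal M).$$

**Region III: $|\xi|\le L$ and $\operatorname{av}_vq_v\ge1-\vartheta^4$.**

*Step 1: separating the large coordinates.* By Lemma 14, there is $a\in[-L,L]$ such that $|\xi_v-a|\le\varepsilon_0$ for all but $\varepsilon_0n$ vertices. Arrange the numbers $|\xi_v-a|$ as $y_1\ge y_2\ge\cdots$. Let $m$ be the largest $j$ with
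$$y_j\ge\tfrac\varepsilon3\sqrt{\log(en/j)},$$
or $m=0$ if there is none. Let $S$ consist of the corresponding first $m$ vertices. Put $B=[n]\setminus S$ and $p=m/n\le\varepsilon_0$. When $m=0$, factors of the form $p^{Cm}$ below are read as $1$.

The mean of $\xi_B$ differs from $a$ by at most $\varepsilon_0+C\varepsilon_0\sqrt{\log(1/\varepsilon_0)}\le\varepsilon/10$. Consider the translates of $\xi$ along $\mathbf 1$ for which $|\sum_B\xi_v|\le s\sqrt n$. They form a segment of length at least $2s$. They all lie in the set $\Omega_S\subset[-3L,3L]^n$ defined by
$$\Big|\sum_{v\in B}\xi_v\Big|\le s\sqrt n,\qquad\frac1n\sum_{v\in B}e^{\xi_v^2/\varepsilon^2}\le2,\qquad\xi_v^2\ge\frac{\varepsilon^2}{36}\log\frac ep\quad(v\in S).$$
For $\xi\in\Omega_S$, the projection of $\xi$ on $H$ has squared norm at least $|\xi_B|^2+\frac12|\xi_S|^2-2s^2$. Since $\delta s\le1$, Region III contributes at most
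$$\frac Cs\sum_{|S|\le\varepsilon_0n}I_S,\qquad I_S=e^{-c\varepsilon^2\delta^2m}\int_{\Omega_S}e^{-\delta^2|\xi_B|^2/2}|\chi(\xi)|\,d\xi.\tag{19}$$

*Step 2: a pointwise bound.* Let $\xi\in\Omega_S$, and let $\xi'\in\mathcal C$ be any vector that agrees with $\xi$ on $B$. Below, $R,Q,\Delta$ are evaluated at $\xi'$, while $q_v$ is evaluated at $\xi$. For $v\in S$, put
$$F_v(t)=\frac{e^{-\kappa w_v^2}}n\sum_{u\in B}K((w_v,t),x_u)b(x_u),\qquad\alpha_v^{-1}=\max\big(p^{1/16}q_v^{1/8},\,|F_v(\xi_v)|\big).$$
In Lemma 11, take $a_u=b(x_u)$ for $u\in B$, and $a_v=e^{-\kappa w_v^2}\alpha_v$ for $v\in S$.

Write $M=\mathbf e\mathbf e^T+R'$ and $R'=R+W$. The symmetric matrix $W$ vanishes on $B\times B$, so its rank is at most $2m$. Note that $\frac1n\sum_S\alpha_v^8q_v\le\sqrt p$. By Lemma 12 and (9), the blocks of $M$ outside $B\times B$ have norm at most $Cp^{1/16}$. Together with Lemma 15(a), this gives
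$$\|R\|,\|R'\|\le\tfrac1{10},\qquad\|W\|\le\tfrac15,\qquad\|R'\|_{\rm tr}\le1+m.$$

Decompose $M$ into blocks along $\mathbb C\mathbf e\oplus\mathbf e^\perp$. The diagonal blocks have norms $|1+\mathbf e^TR'\mathbf e|$ and at most $\frac1{10}$. The off-diagonal blocks have norm at most $|R'\mathbf e|$. Hence
$$\|M\|\le|1+\mathbf e^TR'\mathbf e|+\tfrac54|R'\mathbf e|^2\le1+\operatorname{Re}\mathbf e^TR'\mathbf e+2|R'\mathbf e|^2.$$

Split $\mathbf e=\mathbf e_B+\mathbf e_S$, so that $|\mathbf e_S|=\sqrt p$. The choice of $\alpha_v$ ensures that $|\sum_{u\in B}M_{vu}|\le1$ for $v\in S$. The vector $W\mathbf e_B$ is supported on $S$, so $|W\mathbf e_B|\le2.1\sqrt p+|R\mathbf e|$. It follows that
$$|R'\mathbf e|\le3\sqrt p+2|R\mathbf e|,\qquad|\mathbf e^TW\mathbf e|\le6p+|R\mathbf e|^2.$$
Therefore $\|M\|\le1+Q+50p$.

The $(j+1)$-st singular value of $M$ is at most the $j$-th singular value of $R'$. Lemma 11 with $t=(1+1/N)(1+Q+50p)$ now gives
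$$|\chi(\xi)|\le C\sqrt N\,e^{NQ/2}\,C^{dm}\prod_{u\in B}|b(x_u)|^{-d}\prod_{v\in S}e^{d\kappa w_v^2}\alpha_v^{-d}.\tag{20}$$

*Step 3: integrating over $\xi_S$.* By (9) and the definition of $\Delta$, for $v\in S$ we have
$$|F_v(\xi_v)|\le\Delta+C\sqrt p+2e^{-V\xi_v^2/2}\le\Delta+Cp^{\varepsilon^2/100}.$$
Since $\Delta\le C$ and $d\ge16k$, it follows that
$$\alpha_v^{-d}\le C^d\big(\Delta+p^{\varepsilon^2/100}\big)^{d/2}\big(q_v^k+|F_v(\xi_v)|^{8k}\big).$$
The functions $F_v$ depend on $\xi$ only through $\xi_B$. By Lemma 6(b) and (9), $\int_{-3L}^{3L}|F_v|^{8k}\le C$.

Fix $\xi_B$ and $\xi'$, and integrate (20) over those $\xi_S$ with $\xi\in\Omega_S$. Use Lemma 13 for the integral and Lemma 6(a) for $\sum_Sw_v^2$. By our choice of constants, both $C^{dm}$ and $(C/p)^{Cm}$ are at most $p^{-\kappa dm}$. We obtain
$$\int|\chi|\,d\xi_S\le C\sqrt N\,p^{-C\kappa dm}\,e^{NQ/2}\big(\Delta+p^{\varepsilon^2/100}\big)^{dm/2}\prod_{u\in B}|b(x_u)|^{-d}.\tag{21}$$

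*Step 4: integrating over $\xi_B$.* Draw $\xi'_S$ with independent $N(0,s^2)$ coordinates. For every admissible $\xi_B$, the vector $\xi'$ lies in $\mathcal C$ with probability at least $1/2$. So we may average (21) over $\xi'_S$, with the indicator of $\mathcal C$, at the cost of a factor $2$.

By (2),
$$|b(x_u)|^{-d}e^{-\delta^2\xi_u^2/2}=\big(\sqrt{2\pi}\,s\,b_0^{-d}e^{d\gamma w_u^2/2}\big)\cdot\frac{e^{-\xi_u^2/(2s^2)}}{\sqrt{2\pi}\,s}.$$
The product of the first factors over all $u\in[n]$ is $\sqrt{2\pi}\,s\mathcal M$. By (2) and Lemma 6(a), omitting those with $u\in S$ costs at most $s^{-m}(C/p)^{Cm}$. Also $s^{-1}e^{-c\varepsilon^2\delta^2}\le d$. Thus
$$I_S\le Cs\sqrt N\,\mathcal M\,p^{-C\kappa dm}\ \mathbb E\Big[\mathbf 1_{\mathcal C}\,e^{NQ/2}\big(\Delta+p^{\varepsilon^2/100}\big)^{dm/2}\Big],$$
where the expectation is over $\xi'\sim N(0,s^2I_n)$.

For $m\ge1$, Lemma 15(c) with $y=p^{1/4}$ gives
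$$\mathbb E\Big[\mathbf 1_{\mathcal C}\big(\Delta+p^{\varepsilon^2/100}\big)^{dm}\Big]\le\big(2p^{\varepsilon^2/100}\big)^{dm}+C^{dm}e^{-c\kappa dm/\sqrt p}\le p^{c\varepsilon^2dm}.$$
Apply Cauchy–Schwarz and Lemma 15(b). Since $\kappa=\varepsilon^3$ and $\varepsilon^2d$ is large, we get
$$I_S\le Cs\sqrt N\,n^{1/4}\mathcal M\,p^{2m}\qquad\text{for all }m\ge0.$$
Finally, $\sum_{m\le\varepsilon_0n}\binom nm(m/n)^{2m}\le\sum_m(e\varepsilon_0)^m\le2$. By (19), Region III contributes at most $C_dn^{3/4}\mathcal M$.

This proves (5), and with it Proposition 7. ∎
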